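\documentclass[a4paper,10pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\la}[1]{\langle #1\rangle}
\DeclareMathOperator{\capa}{cap}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\Div}{div}

\title[Capacitary Li--Yau inequalities]{Capacitary Li--Yau Inequalities and the Density of Varifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We extend the Li--Yau inequality to integral varifolds $V$ of finite mass and dimension $m\geq3$, in the form
\begin{align*}
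\int_{\R^n}\sup_{r>0}\frac{\|V\|(B(x,r))}{\omega_mr^m}\;d\HH^{m-2}_\infty(x)\leq C\int_{\R^n}|H|^2\;d\|V\|,
\end{align*}
where $\HH^{m-2}_\infty$ is the Hausdorff content. The number $2$ can be replaced on both sides by any $p\in(1,2)$. For $2<p<m$ it cannot, and we determine the optimal Riesz capacity for a weak-type substitute. It follows that for $H\in L^p$, $1<p\leq2$, the density exists and is finite $\HH^{m-p}$ almost everywhere. This is the endpoint missing from the known dimension bound, and it is sharp. We also deduce that the singular stratum of codimension two is rectifiable when $H\in L^2$.
\end{abstract}

\maketitle

\section{Introduction}

Let $2\leq m<n$, let $V$ be an $m$-dimensional varifold in an open set $U\subset\R^n$ with weight $\mu=\|V\|$, and write
\begin{align*}
\theta(x,r):=\frac{\mu(B(x,r))}{\omega_mr^m},\qquad\Theta(x):=\lim_{r\to0}\theta(x,r)
\end{align*}
for its density ratios and its density. Balls are open, and $\omega_m$ is the volume of the unit ball of $\R^m$. We say that $V$ has mean curvature $H\in L^p_{loc}(\mu)$ if
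\begin{align}\label{firstvariation}
\int\Div_SX(y)\;dV(y,S)=-\int H\cdot X\;d\mu\qquad\text{for all }X\in C^1_c(U;\R^n).
\end{align}
When $p>m$, the monotonicity formula shows that $\Theta(x)$ exists and is finite at every point \cite{Allard}, \cite[\S17]{SimonBook}. The study of tangent cones and singularities rests on this fact.

For surfaces the same is true at the critical exponent. The inequality below is due to P.~Li and S.-T.~Yau \cite{LY} for immersions. L.~Simon \cite{SimonWillmore} derived it from the monotonicity formula, and E.~Kuwert and R.~Sch\"atzle \cite[Appendix A]{KS} carried this over to varifolds.

\begin{theorem}\label{knownLY}
Let $V$ be an integral $2$-varifold in $\R^n$ with finite mass and mean curvature $H\in L^2(\mu)$. Then $\Theta(x)$ exists for every $x\in\R^n$, and
\begin{align*}
\Theta(x)\leq\frac1{16\pi}\int|H|^2\;d\mu.
\end{align*}
\end{theorem}

When $p<m$ there are exceptional points, and the question is how many. This range contains the Willmore energy in every dimension $m\geq3$, and so also almost every time slice of a Brakke flow. The best results known to us are those of U.~Menne \cite[2.9--2.11]{Menne} and L.~De Masi \cite[Theorem 1.4]{DeMasi}, which give parts (i) and (ii), respectively, of

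\begin{theorem}\label{knowndensity}
Let $1<p<m$ and let $V$ have mean curvature $H\in L^p_{loc}(\mu)$.
\begin{itemize}
\item[(i)] If $V$ is rectifiable and $\Theta\geq1$ $\mu$ almost everywhere, then at $\HH^{m-p}$ almost every point the lower density is either zero or at least one.
\item[(ii)] For every $\gamma>m-p$, the density exists and is finite $\HH^\gamma$ almost everywhere.
\end{itemize}
\end{theorem}

Thus the lower bound is known at the dimension $m-p$ dictated by scaling, while existence and finiteness are left open there. De Masi compares (ii) with the theorem of H.~Federer and W.~P.~Ziemer \cite{FZ} on Lebesgue points of Sobolev functions, and this comparison speaks against the endpoint. Indeed, a compact set $K\subset\R^m$ with $0<\HH^{m-p}(K)<\infty$ has zero $p$-capacity, so some non-negative $f\in W^{1,p}(\R^m)$ tends to $+\infty$ at each of its points. The plane $\R^m$ with multiplicity $(1+f)^p$ then satisfies all the hypotheses of Theorem \ref{knowndensity}, with $H=p\nabla f/(1+f)$, and has infinite density on $K$.

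We show that for integral varifolds and $1<p\leq2$ the endpoint nevertheless holds. In the example $H$ is tangential, whereas by a theorem of K.~Brakke \cite[5.8]{Brakke} the mean curvature of an integral varifold is \emph{perpendicular}:
\begin{align}\label{perp}
H(y)\perp S\qquad\text{for $V$ almost every }(y,S).
\end{align}
This is the only consequence of integrality that our inequalities use.

To state them, let $0<\beta<n$. The Hausdorff content of a set, and the Choquet integral of a function $g\geq0$, are
\begin{align*}
\HH^\beta_\infty(E)&:=\inf\Big\{\sum_ir_i^\beta:E\subset\bigcup_iB(x_i,r_i)\Big\},\\
\int g\;d\HH^\beta_\infty&:=\int_0^\infty\HH^\beta_\infty(\{g>t\})\;dt.
\end{align*}
The Riesz capacities with the same scaling are, for $1<s<\infty$,
\begin{align*}
\capa^\beta_s(E):=\inf\big\{\|\varphi\|_{L^s(\R^n)}^s:\varphi\geq0,\ |\cdot|^{\alpha-n}*\varphi\geq1\text{ on }E\big\},\qquad\alpha=\frac{n-\beta}s.
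\end{align*}
They vanish on sets of finite $\HH^\beta$ measure, and their class of null sets grows with $s$ \cite[Chapter 5]{AH}. Finally, when $U=\R^n$ we put $\M V(x):=\sup_{r>0}\theta(x,r)$. Our main result is

\begin{theorem}\label{main}
Let $1<p<m$, and let $V$ be an $m$-varifold in $\R^n$ with finite mass and perpendicular mean curvature $H\in L^p(\mu)$.
\begin{itemize}
\item[(i)] If $p\leq2$, then with $C=C(n,m,p)$,
\begin{align*}
\int_{\R^n}\M V\;d\HH^{m-p}_\infty\leq C\int|H|^p\;d\mu.
\end{align*}
\item[(ii)] If $p>2$, then with $C=C(n,m,p)$ and for all $t>0$,
\begin{align*}
\capa^{m-p}_{p/2}(\{\M V>t\})\leq\frac Ct\int|H|^p\;d\mu.
\end{align*}
\end{itemize}
\end{theorem}

For example, an immersion $F:\Sigma\to\R^n$ of a closed manifold of dimension $m\geq3$ satisfies
\begin{align*}
\sum_{k=1}^\infty\HH^{m-2}_\infty\big(\{x:\#F^{-1}(x)\geq k\}\big)\leq C\int_\Sigma|H|^2.
\end{align*}
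For $m=2$ the left side would be the largest multiplicity of $F$, so this extends the Li--Yau inequality, apart from its constant. A local form of the same estimates gives the endpoint in Theorem \ref{knowndensity}(ii).

\begin{corollary}\label{density}
Let $1<p<m$, and let $V$ be an $m$-varifold in $U$ with perpendicular mean curvature $H\in L^p_{loc}(\mu)$. There is a set $Z\subset U$ with
\begin{align*}
\HH^{m-p}(Z)=0\quad\text{if }p\leq2,\qquad\capa^{m-p}_{p/2}(Z)=0\quad\text{if }p>2,
\end{align*}
such that $\Theta(x)$ exists and is finite for all $x\in U\setminus Z$. If $V$ is integral, then at these points tangent varifolds exist, and each is a stationary integral cone, possibly zero.
\end{corollary}

A.~Naber and D.~Valtorta \cite{NV} proved that the singular strata of an integral varifold with bounded mean curvature are rectifiable. When $H$ is only square integrable, Theorem \ref{knowndensity} does not even provide tangent cones on the stratum of codimension two. Let $\mathcal{S}^{m-2}$ be the set of points of $U$ at which no tangent varifold is a stationary cone (possibly zero) invariant along an $(m-1)$-dimensional subspace.

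\begin{corollary}\label{strata}
Let $m\geq3$ and let $V$ be an integral $m$-varifold in $U$ with mean curvature $H\in L^2_{loc}(\mu)$. Then $\mathcal{S}^{m-2}$ is $(m-2)$-rectifiable, that is, $\HH^{m-2}$ almost all of it is covered by countably many Lipschitz images of $\R^{m-2}$.
\end{corollary}

The set functions in these results are the right ones, and the change at $p=2$ is not an artifact of the proof.

\begin{theorem}\label{sharp}
Let $1<p<m$.
\begin{itemize}
\item[(i)] If $\HH^{m-p}(E)=0$, there is an integral $m$-varifold of finite mass with $H\in L^p(\mu)$ whose upper density is infinite at every point of $E$.
\item[(ii)] Let $p>2$ and $n\geq m+2$. Theorem \ref{main}(ii) fails, even for compactly supported integral varifolds, if $\capa^{m-p}_{p/2}$ is replaced by $\HH^{m-p}_\infty$ or by $\capa^{m-p}_s$ with $1<s<p/2$. Moreover, some rectifiable varifold with perpendicular mean curvature in $L^p(\mu)$ has infinite density on a set of positive $\HH^{m-p}$ measure.
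\end{itemize}
\end{theorem}

We do not settle the case $p=1$. There we obtain existence of the density $\HH^{m-1}$ almost everywhere only for $H\in L\log L$, see Remark \ref{pone}.

To prove Theorem \ref{main} we average the monotonicity identity over its centre against a Frostman measure. By \eqref{perp}, the error term involves the same normal component as the positive term of the identity, and we absorb the former into the latter. For $p<2$ this is done by the splitting argument of L.~I.~Hedberg \cite{Hedberg}, and for $p>2$ by a variant of Wolff's inequality \cite{HW}. Both arguments diverge logarithmically at $p=2$. In that case we use a vector field attached to two centres to show that the tilt in the direction joining them does not concentrate at either one (Lemma \ref{tilt}). This is similar in spirit to Simon's estimates near cylindrical cones \cite{SimonCylindrical}, but requires no closeness to a cone.

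\section{Preliminaries}

We use the terminology of \cite{Allard,SimonBook}. Under an integral $dV(y,S)$, we write $v^\perp$ for the projection of a vector $v$ onto $S^\perp$, and $z:=y-x$ when a centre $x$ is given. The letters $c,C$ denote positive constants which, unless stated otherwise, depend only on the dimensions and exponents.

If a measure $\sigma$ satisfies
\begin{align}\label{growth}
\sigma(B(x,r))\leq r^\beta\qquad\text{for all }x\in\R^n,\ r>0,
\end{align}
then summation over dyadic annuli gives, for all $y\in\R^n$ and $\delta>0$,
\begin{align}
\int_{|x-y|\geq\delta}|x-y|^{-b}\;d\sigma(x)&\leq C\delta^{\beta-b}&&\text{if }b>\beta,\label{far}\\
\int_{|x-y|\leq\delta}|x-y|^{-b}\;d\sigma(x)&\leq C\delta^{\beta-b}&&\text{if }0\leq b<\beta.\label{near}
\end{align}
By Frostman's lemma \cite[Theorem 8.8]{Mattila}, a Borel set of positive $\HH^\beta$ measure contains the compact support of a non-zero measure satisfying \eqref{growth}. We also need the version for functions due to D.~R.~Adams \cite{Adams} (see also \cite{YY}): for lower semicontinuous $g\geq0$,
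\begin{align}\label{duality}
\int g\;d\HH^\beta_\infty\leq C\sup\Big\{\int g\;d\sigma:\sigma\text{ has compact support and satisfies }\eqref{growth}\Big\}.
\end{align}

For the Riesz capacities the corresponding role is played by the Wolff potential
\begin{align*}
W^\beta_s\sigma(x):=\int_0^\infty\Big(\frac{\sigma(B(x,r))}{r^\beta}\Big)^{\frac1{s-1}}\frac{dr}r.
\end{align*}
Capacitability, the dual definition of capacity and Wolff's inequality \cite[Sections 2.3, 2.5 and 4.5]{AH} show that for Borel sets $E$
\begin{align}\label{wolff}
c\capa^\beta_s(E)\leq\sup_\sigma\Big(\int W^\beta_s\sigma\;d\sigma\Big)^{1-s}\leq C\capa^\beta_s(E),
\end{align}
where $\sigma$ ranges over the probability measures with compact support in $E$.

Let $1<p<m$. We call a finite measure $\sigma$ with compact support \emph{$p$-admissible} if either $p\leq2$ and \eqref{growth} holds with $\beta=m-p$, or $p>2$ and $W^{m-p}_{p/2}\sigma\leq1$ $\sigma$ almost everywhere.

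\begin{lemma}\label{admissible}
If $2<p<m$ and $E$ is a Borel set, then
\begin{align*}
\capa^{m-p}_{p/2}(E)\leq C\sup\{\sigma(E):\sigma\text{ is $p$-admissible},\ \spt\sigma\subset E\}.
\end{align*}
\end{lemma}

\begin{proof}
Put $s=p/2$ and $W=W^{m-p}_s$. Let $\sigma$ be as in \eqref{wolff} with $w:=\int W\sigma\,d\sigma<\infty$. The restriction of $(2w)^{1-s}\sigma$ to $\{W\sigma\leq2w\}$ is $p$-admissible, and by Chebyshev's inequality its mass is at least $\frac12(2w)^{1-s}$.
\end{proof}

In the next two lemmas $V$ has perpendicular mean curvature $H\in L^1_{loc}(\mu)$. For $0<r\leq R$ and $\overline B(x,R)\subset U$, the monotonicity identity \cite[\S17]{SimonBook} reads
\begin{align}\label{monotonicity}
\begin{split}
\omega_m\theta(x,r)&+\int_{B(x,R)\setminus B(x,r)}\frac{|z^\perp|^2}{|z|^{m+2}}\;dV\\
&=\omega_m\theta(x,R)-\frac1m\int_{B(x,R)}H\cdot z^\perp\Big(\frac1{\max\{|z|,r\}^m}-\frac1{R^m}\Big)\;dV.
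\end{split}
\end{align}
When the two spheres are $\mu$-null, this is \eqref{firstvariation} for $X=(\max\{|z|,r\}^{-m}-R^{-m})_+z$ together with \eqref{perp}. Other radii are reached by a limit from below. Define
\begin{align*}
\D_R(x):=\int_{B(x,R)\setminus\{x\}}\frac{|z^\perp|^2}{|z|^{m+2}}\;dV,\qquad
\E_R(x):=\int_{B(x,R)\setminus\{x\}}\frac{|H||z^\perp|}{|z|^m}\;dV.
\end{align*}

\begin{lemma}\label{pointwise}
If $\overline B(x,R)\subset U$, then
\begin{align*}
\sup_{0<r\leq R}\theta(x,r)+\D_R(x)\leq C\big(\theta(x,R)+\E_R(x)\big).
\end{align*}
If $\E_R(x)<\infty$, then $\Theta(x)$ exists and is finite.
\end{lemma}

\begin{proof}
The inequality is immediate from \eqref{monotonicity}. If $\E_R(x)<\infty$, the right side of \eqref{monotonicity} has a finite limit as $r\to0$, by dominated convergence. The integral on the left tends to $\D_R(x)<\infty$, so $\theta(x,r)$ converges as well.
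\end{proof}

The following estimate is the key to the case $p=2$.

\begin{lemma}\label{tilt}
Let $0<\rho\leq r$ and $\overline B(x,2r)\subset U$, and write $\la z:=\max\{|z|,\rho\}$. For every $v\in\R^n$,
\begin{align*}
\int_{B(x,r)}\frac{|v^\perp|^2}{\la z^{m-3/2}}\;dV
&\leq C\int_{B(x,2r)}\Big(\frac{|v^\perp|^2}{r^{m-3/2}}+\frac{|v|^2|z^\perp|^2}{\la z^{m+1/2}}\Big)\;dV\\
&\quad+C\int_{B(x,2r)}|H|\Big(\frac{|v||v^\perp|}{\la z^{m-5/2}}+\frac{|v|^2|z^\perp|}{\la z^{m-3/2}}\Big)\;dV.
\end{align*}
\end{lemma}

\begin{proof}
Let $f$ be a smooth function of $t=|z|^2/2$, put $\phi:=mf+2tf'$, and consider
\begin{align*}
X:=\phi\,(v\cdot z)\,v-\big(f'(v\cdot z)^2+f|v|^2\big)z.
\end{align*}
Here and below $f$, $\phi$ and their derivatives are evaluated at $t$. Identifying $S$ with the orthogonal projection onto it, we compute
\begin{align*}
\Div_SX&=\phi|Sv|^2+(\phi'-2f')(v\cdot z)\,Sv\cdot Sz\\
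&\quad-\big(f''(v\cdot z)^2+f'|v|^2\big)|Sz|^2-m\big(f'(v\cdot z)^2+f|v|^2\big).
\end{align*}
Substitute $Sa\cdot Sb=a\cdot b-a^\perp\cdot b^\perp$. The terms without normal components add up to
\begin{align*}
|v|^2(\phi-mf-2tf')+(v\cdot z)^2\big(\phi'-(m+2)f'-2tf''\big)=0,
\end{align*}
and therefore
\begin{align}\label{divergence}
\begin{split}
\Div_SX&=-\phi|v^\perp|^2-(\phi'-2f')(v\cdot z)\,v^\perp\cdot z^\perp\\
&\quad+\big(f''(v\cdot z)^2+f'|v|^2\big)|z^\perp|^2.
\end{split}
\end{align}

Fix a smooth $\eta$ which equals $1$ on $[0,1]$ and $0$ on $[3,\infty)$, and take
\begin{align*}
f(t):=\eta(2t/r^2)\,(2t+\rho^2)^{(3/2-m)/2}.
\end{align*}
Then $X$ has compact support in $B(x,2r)$, and $|f^{(l)}|\leq C\la z^{3/2-m-2l}$ for $l=0,1,2$. On $B(x,r)$ we have $2tf'\geq(\frac32-m)f$, so that $\phi\geq\frac32f\geq c\la z^{3/2-m}$. Outside $B(x,r)$ we have $|\phi|\leq Cr^{3/2-m}$. Hence \eqref{firstvariation} and \eqref{divergence} bound $\int_{B(x,2r)}|v^\perp|^2\la z^{3/2-m}\,dV$ by
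\begin{align*}
C\int_{B(x,2r)}\Big(\frac{|v^\perp|^2}{r^{m-3/2}}+\frac{|v||v^\perp||z^\perp|}{\la z^{m-1/2}}+\frac{|v|^2|z^\perp|^2}{\la z^{m+1/2}}+|H\cdot X|\Big)\;dV.
\end{align*}
The second term is at most $\varepsilon|v^\perp|^2\la z^{3/2-m}$ plus $\varepsilon^{-1}$ times the third, and we absorb the first part by taking $\varepsilon$ small. By \eqref{perp} we have $|H\cdot X|\leq|H||X^\perp|$, which gives the last two terms in the statement.
\end{proof}

Finally we record a criterion for rectifiability. For an integer $1\leq k<n$ let
\begin{align*}
b_\sigma(x,r)^2:=\inf_Pr^{-k-2}\int_{B(x,r)}\dist(x',P)^2\;d\sigma(x'),
\end{align*}
where $P$ ranges over the affine $k$-planes.

\begin{lemma}\label{criterion}
Let $F\subset\R^n$ be a Borel set. Suppose that every measure $\sigma$ which has compact support in $F$ and satisfies \eqref{growth} with $\beta=k$ also satisfies
\begin{align}\label{jones}
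\int_0^1b_\sigma(x,r)^2\;\frac{dr}r<\infty\qquad\text{for $\sigma$ almost every }x.
\end{align}
Then $F$ is $k$-rectifiable.
\end{lemma}

\begin{proof}
This argument is from \cite{DF}. By a theorem of J.~Azzam and X.~Tolsa \cite{AT}, a Borel set $F'$ with $\HH^k(F')<\infty$ is $k$-rectifiable if $\HH^k|_{F'}$ satisfies \eqref{jones}. By the upper density theorem, a Borel subset of $F$ of finite $\HH^k$ measure is, up to a null set, a countable union of compact sets $F'$ for which a positive multiple of $\HH^k|_{F'}$ satisfies \eqref{growth}. Every such subset is therefore rectifiable.

C.~De Lellis and I.~Fleschler \cite[Theorem 1.1]{DF} proved that a Borel set which is not $\sigma$-finite for $\HH^k$ contains a closed, purely $k$-unrectifiable set of finite positive measure. Hence $F$ is $\sigma$-finite, and so it is rectifiable.
\end{proof}

\section{Proofs of the Main Results}

All of the positive results are consequences of one local estimate.

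\begin{lemma}\label{key}
Let $1<p<m$, and let $V$ have perpendicular mean curvature $H\in L^p_{loc}(\mu)$. Let $\sigma$ be $p$-admissible, and suppose that $\Omega:=\{y:\dist(y,\spt\sigma)\leq2R\}\subset U$. Then, with $C=C(m,p)$,
\begin{align*}
\int\E_R\;d\sigma\leq C\int\theta(x,2R)\;d\sigma(x)+C\int_\Omega|H|^p\;d\mu.
\end{align*}
\end{lemma}

\begin{proof}
Fix $N\in\mathbb{N}$, and let $\rho:=2^{-N}R$ and $\la z:=\max\{|z|,\rho\}$. Define
\begin{align*}
G_R(y,S):=\int_{B(y,R)}\frac{|z^\perp|}{\la z^m}\;d\sigma(x),\qquad
D_R(y,S):=\int_{B(y,R)}\frac{|z^\perp|^2}{\la z^{m+2}}\;d\sigma(x),
\end{align*}
and define $G_{2R}$, $D_{2R}$ in the same way, with the same $\rho$. These functions are bounded and vanish for $y\notin\Omega$. Put $M(x):=\sup_{\rho\leq r\leq R}\theta(x,r)$ and
\begin{align*}
\mathsf A:=\int M\;d\sigma+\int D_R\;dV,\qquad
\mathsf B:=\int\theta(x,2R)\;d\sigma(x),\qquad
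\mathsf E:=\int_\Omega|H|^p\;d\mu.
\end{align*}
All three numbers are finite. Since $\int_{B(x,\rho)}|z^\perp|^2\rho^{-m-2}\,dV\leq\omega_mM(x)$, the identity \eqref{monotonicity} for $\rho\leq r\leq R$ and Tonelli's theorem give
\begin{align}\label{averaged}
\mathsf A\leq C\mathsf B+C\int|H|G_R\;dV.
\end{align}
We claim that, with $p'=p/(p-1)$ and $C$ independent of $N$,
\begin{align}\label{claim}
\int G_R^{p'}\;dV\leq C(\mathsf A+\mathsf B+\mathsf E).
\end{align}
Given the claim, Young's inequality yields
\begin{align*}
\int|H|G_R\;dV\leq\varepsilon(\mathsf A+\mathsf B+\mathsf E)+C_\varepsilon\mathsf E.
\end{align*}
For small $\varepsilon$, this and \eqref{averaged} imply $\int|H|G_R\,dV\leq C(\mathsf B+\mathsf E)$. As $N\to\infty$ the left side increases to $\int\E_R\,d\sigma$, which proves the lemma. We verify \eqref{claim} in three cases.

\medskip\noindent\emph{The case $1<p<2$.}
Split the integral defining $G_R$ at $|z|=\delta$. By the Cauchy--Schwarz inequality, \eqref{far} and \eqref{near},
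\begin{align}\label{hedberg}
\begin{split}
G_R&\leq D_R^{1/2}\Big(\int_{|z|<\delta}|z|^{2-m}\;d\sigma\Big)^{1/2}+\int_{\delta\leq|z|<R}|z|^{1-m}\;d\sigma\\
&\leq CD_R^{1/2}\delta^{1-p/2}+C\delta^{1-p}.
\end{split}
\end{align}
Where $D_R=0$ we have $G_R=0$, and elsewhere we choose $\delta=D_R^{-1/p}$. Thus $G_R^{p'}\leq CD_R$, which gives \eqref{claim}.

\medskip\noindent\emph{The case $2<p<m$.}
Let $q:=2/(p-2)$ and $r_j:=2^{-j}R$, and put
\begin{align*}
\lambda_j(y):=r_j^{2-m}\sigma(B(y,r_j)),\qquad u:=\sum_{j=0}^N\lambda_j.
\end{align*}
We have $\int_{B(y,R)}\la z^{2-m}d\sigma\leq Cu(y)$, so $G_R^2\leq CD_Ru$. Since $p'/(2-p')=q+1$, Young's inequality gives
\begin{align*}
G_R^{p'}\leq C(D_R+u^{q+1}).
\end{align*}
By telescoping, $u^{q+1}\leq(q+1)\sum_j\lambda_j\big(\sum_{i\leq j}\lambda_i\big)^q$. Let $a_i(x):=r_i^{p-m}\sigma(B(x,2r_i))$. For $y\in B(x,r_j)$ and $i\leq j$ we have $\lambda_i(y)\leq r_i^{2-p}a_i(x)$, and hence
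\begin{align*}
\Big(\sum_{i\leq j}\lambda_i(y)\Big)^q\leq Cr_j^{-2}\Big(\max_{i\leq j}2^{(i-j)(p-2)/2}a_i(x)\Big)^q\leq Cr_j^{-2}\sum_{i\leq j}2^{i-j}a_i(x)^q.
\end{align*}
Writing the factor $\lambda_j(y)$ as an integral in $x$ and applying Tonelli's theorem, we get
\begin{align*}
\int u^{q+1}\;d\mu&\leq C\int\sum_{j=0}^N\theta(x,r_j)\sum_{i\leq j}2^{i-j}a_i(x)^q\;d\sigma(x)\\
&\leq C\int M\,W^{m-p}_{p/2}\sigma\;d\sigma\leq C\mathsf A.
\end{align*}
This gives \eqref{claim}.

\medskip\noindent\emph{The case $p=2$.}
Now $m\geq3$, and \eqref{growth} holds with $\beta=m-2$. For a second centre $x'$ write $z':=y-x'$ and $v:=z'-z=x-x'$. By symmetry,
\begin{align}\label{pairs}
G_R^2\leq2\iint\frac{|z^\perp|}{\la z^m}\frac{|z'^\perp|}{\la{z'}^m}\;d\sigma(x)\,d\sigma(x'),
\end{align}
where the integral is over $x,x'\in B(y,R)$ with $\la z\leq\la{z'}$.

For the pairs with $\la{z'}\leq8\la z$, bound the product by the sum of the squares of its two factors. For fixed $x$ the relevant $x'$ have measure at most $C\la z^{m-2}$, and likewise with the roles exchanged. These pairs therefore contribute at most $CD_R$.

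For the remaining pairs we have $\la{z'}=|z'|$, $\frac78|z'|\leq|v|\leq\frac98|z'|$ and $|v|>7\la z$. Since $|z'^\perp|\leq|z^\perp|+|v^\perp|$, the integrand in \eqref{pairs} is at most
\begin{align*}
C\frac{|z^\perp|^2}{\la z^{m+3/2}|v|^{m-3/2}}+C\frac{|v^\perp|^2}{\la z^{m-3/2}|v|^{m+3/2}}.
\end{align*}
By \eqref{far}, $\int_{|v|\geq\la z}|v|^{3/2-m}d\sigma(x')\leq C\la z^{-1/2}$, so the first term also contributes at most $CD_R$. Consequently $\int G_R^2\,dV\leq C\mathsf A+C\mathsf T$, where
\begin{align*}
\mathsf T:=\iint_{7\rho<|v|<9R/8}\frac1{|v|^{m+3/2}}\int_{B(x,|v|/7)}\frac{|v^\perp|^2}{\la z^{m-3/2}}\;dV\,d\sigma(x)\,d\sigma(x').
\end{align*}

Apply Lemma \ref{tilt} to the inner integral, with $r=|v|/7$. For $y\in B(x,2r)$ we have
\begin{align*}
\la z\leq\tfrac27|v|,\qquad\tfrac57|v|\leq|z'|=\la{z'}\leq\tfrac97|v|<2R.
\end{align*}
Using $|v^\perp|\leq|z^\perp|+|z'^\perp|$, we see that $|v|^{-m-3/2}$ times the integrand on the right side of Lemma \ref{tilt} is at most
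\begin{align*}
C\Big(\frac{|z'^\perp|^2}{|z'|^{2m}}+\frac{|H||z'^\perp|}{|z'|^{m+1/2}\la z^{m-5/2}}\Big)
+\frac C{|v|^{m-1/2}}\Big(\frac{|z^\perp|^2}{\la z^{m+1/2}}+\frac{|H||z^\perp|}{\la z^{m-3/2}}\Big).
\end{align*}
Fix $(y,S)$. Integrate the first summand in $x$ over $\{|z|\leq|z'|\}$ using \eqref{near}, and the second in $x'$ over $\{|v|\geq\la z\}$ using \eqref{far}. The results are bounded, respectively, by
\begin{align*}
C\Big(\frac{|z'^\perp|^2}{\la{z'}^{m+2}}+\frac{|H||z'^\perp|}{\la{z'}^m}\Big)
\qquad\text{and}\qquad
C\Big(\frac{|z^\perp|^2}{\la z^{m+2}}+\frac{|H||z^\perp|}{\la z^m}\Big).
\end{align*}
Integration in the remaining variables shows that
\begin{align*}
\mathsf T\leq C\int\big(D_{2R}+|H|G_{2R}\big)\;dV.
\end{align*}

Let $h(y):=R^{-m}\sigma(B(y,2R))$, so that $\int h\,d\mu\leq C\mathsf B$ and $R^2h\leq C$. Then $D_{2R}\leq D_R+h$ and $G_{2R}\leq G_R+Rh\leq G_R+Ch^{1/2}$. Altogether,
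\begin{align*}
\int G_R^2\;dV\leq C(\mathsf A+\mathsf B+\mathsf E)+C\mathsf E^{1/2}\Big(\int G_R^2\;dV\Big)^{1/2}.
\end{align*}
The left side is finite, so \eqref{claim} follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $\sigma$ be $p$-admissible. By Lemmas \ref{pointwise} and \ref{key},
\begin{align*}
\int\sup_{0<r\leq R}\theta(x,r)\;d\sigma(x)\leq CR^{-m}\mu(\R^n)\sigma(\R^n)+C\int|H|^p\;d\mu.
\end{align*}
Letting $R\to\infty$ we find $\int\M V\,d\sigma\leq C\int|H|^p\,d\mu$. The function $\M V$ is lower semicontinuous, so (i) follows from \eqref{duality}. Part (ii) follows from Lemma \ref{admissible} with $E=\{\M V>t\}$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{density}]
Let $Z_1$ be the Borel set of $x\in U$ such that $\E_R(x)=\infty$ for one, and hence every, $R>0$ with $\overline B(x,R)\subset U$. By Lemma \ref{key}, no non-zero $p$-admissible measure has its support in $Z_1$. Thus $Z_1$ is null in the required sense, by Frostman's lemma if $p\leq2$ and by Lemma \ref{admissible} if $p>2$. Outside $Z_1$ the density exists and is finite by Lemma \ref{pointwise}.

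Let $\psi:=|H|^p\mu$, and let $Z_2$ be the set of $x\in U\setminus Z_1$ at which
\begin{align*}
\limsup_{r\to0}r^{p-m}\psi(B(x,r))>0.
\end{align*}
We use the density theorems \cite[Theorem 3.2]{SimonBook} three times. First, $Z_2$ is $\sigma$-finite for $\HH^{m-p}$, so $\HH^m(Z_2)=0$. Next, $\Theta$ is finite on $Z_2$, so $\mu(Z_2)=0$ and $\psi(Z_2)=0$. Finally, this forces $\HH^{m-p}(Z_2)=0$. We take $Z:=Z_1\cup Z_2$.

Suppose that $V$ is integral and $x\in U\setminus Z$. H\"older's inequality gives
\begin{align*}
r^{1-m}\int_{B(x,r)}|H|\;d\mu\leq C\theta(x,r)^{1/p'}\big(r^{p-m}\psi(B(x,r))\big)^{1/p}\to0.
\end{align*}
By Allard's compactness theorem \cite[6.4]{Allard}, every sequence of blow-ups at $x$ has a subsequence converging to a stationary integral varifold. The density ratios of the limit about the origin all equal $\Theta(x)$, so it is a cone \cite[Theorem 19.3]{SimonBook}.
\end{proof}

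\begin{remark}\label{pone}
Suppose that $H$ is perpendicular and $|H|\log(e+|H|)\in L^1_{loc}(\mu)$, and let $\sigma$ satisfy \eqref{growth} with $\beta=m-1$. The first line of \eqref{hedberg}, with $\delta=\min\{R,1/D_R\}$, gives $G_R\leq C\log(e+RD_R)$. Since
\begin{align*}
|H|\log(e+RD_R)\leq|H|\log(e+R|H|/\varepsilon)+\varepsilon D_R,
\end{align*}
the absorption in \eqref{averaged} still applies, and $\int\E_R\,d\sigma<\infty$. As above, the density exists and is finite $\HH^{m-1}$ almost everywhere. We do not know whether the logarithm can be removed.
\end{remark}

\begin{proof}[Proof of Corollary \ref{strata}]
Put $k:=m-2$ and
\begin{align*}
\Lambda(x,r):=\min r^{-m}\int_{B(x,r)}\sum_{l=1}^{k+1}|e_l^\perp|^2\;dV,
\end{align*}
where the minimum is over orthonormal systems $e_1,\dots,e_{k+1}$. Let $F_i$ be the set of $x$ such that $\overline B(x,4/i)\subset U$ and $\Lambda(x,r)\geq1/i$ for $0<r<1/i$. It suffices to test rational radii, so $F_i$ is a Borel set.

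We claim that $\mathcal{S}^{m-2}\subset Z\cup\bigcup_iF_i$, with $Z$ as in Corollary \ref{density}. At any other point of $U$ we have $\liminf_{r\to0}\Lambda(x,r)=0$. Hence there are a tangent cone $V_0$ and an orthonormal system such that $e_l\in S$ for $V_0$ almost every $(y,S)$ with $|y|<1$, and then for $V_0$ almost every $(y,S)$ by homogeneity. Testing the stationarity of $V_0$ with $\zeta e_l$ gives $\int\partial_{e_l}\zeta\,d\|V_0\|=0$ for all $\zeta\in C^1_c(\R^n)$. So $V_0$ is invariant along $e_1,\dots,e_{m-1}$, which proves the claim.

It remains to check that each $F_i$ satisfies the hypothesis of Lemma \ref{criterion}. We follow the $L^2$ subspace approximation argument of \cite{NV}. Let $\sigma$ be as in that lemma, $x\in\spt\sigma$ and $r<1/i$. Let $\bar x$ be the barycentre of $\sigma$ on $B(x,r)$. Let $\lambda_1\geq\dots\geq\lambda_n\geq0$ be the eigenvalues of $\int_{B(x,r)}(x'-\bar x)\otimes(x'-\bar x)\,d\sigma(x')$, with orthonormal eigenvectors $e_l$. For every $(y,S)$,
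\begin{align*}
\lambda_{k+1}\sum_{l=1}^{k+1}|e_l^\perp|^2\leq\int_{B(x,r)}|(x'-\bar x)^\perp|^2\;d\sigma(x')\leq\int_{B(x,r)}|(x'-y)^\perp|^2\;d\sigma(x').
\end{align*}
Integrate with respect to $V$ over $B(x,r)$. Since $b_\sigma(x,r)^2\leq nr^{-k-2}\lambda_{k+1}$, we obtain
\begin{align*}
b_\sigma(x,r)^2\leq\frac{ni}{r^k}\int_{B(x,r)}\frac1{r^{m+2}}\int_{B(x',2r)}|(y-x')^\perp|^2\;dV\,d\sigma(x').
\end{align*}
By Tonelli's theorem and $\sigma(B(x',r))\leq r^k$,
\begin{align*}
\int\int_0^{1/i}b_\sigma(x,r)^2\;\frac{dr}r\,d\sigma(x)\leq Ci\int\D_{2/i}\;d\sigma.
\end{align*}
The measure $\sigma$ is $2$-admissible, so the right side is finite by Lemmas \ref{pointwise} and \ref{key}. This gives \eqref{jones}.
\end{proof}

The examples for $p>2$ come from the holomorphic curves $\zeta\mapsto(a\zeta^k,b\zeta^{k'})$, which join a plane of multiplicity $k$ to one of multiplicity $k'$. We pass slowly through these curves as we approach a Cantor set.

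Let $2<p<m$ and $\beta:=m-p\in(0,m-2)$. Fix a self-similar Cantor set $K$ in the unit ball of $\R^{m-2}$ which carries a probability measure $\sigma_0$ with
\begin{align}\label{cantor}
cr^\beta\leq\sigma_0(B(x,r))\leq Cr^\beta\qquad\text{for }x\in K,\ 0<r\leq1.
\end{align}
We identify $K$ with $K\times\{0\}\subset\R^{m-2}\times\mathbb{C}^2$.

\begin{lemma}\label{example}
For every large $N$ there is a compactly supported integral $m$-varifold $V_N$ in $\R^{m-2}\times\mathbb{C}^2$, of mass at most $C$, whose mean curvature satisfies
\begin{align*}
\int|H|^p\;d\|V_N\|\leq CN^{m+2-p},
\end{align*}
and for which $\theta(x,r)\geq N^m$ whenever $x\in K$ and $0<r\leq\delta_N:=ce^{-N^2}$.
\end{lemma}

\begin{proof}
\emph{Step 1. The construction.}
In this proof $y\in\R^{m-2}$. Let $d(y)$ be the regularized distance to $K$ \cite[Chapter VI, \S2]{Stein}. Let $g>0$ be smooth, with $g(t)=1$ for $t\leq1$ and $g(t)=t$ for $t\geq2$. For $r>0$ put $\ell(y,r):=d(y)g(r/d(y))$, and $\ell(y,r):=r$ if $y\in K$. Then $\ell$ is smooth and comparable to $\dist(y,K)+r$, and $|\nabla\ell|+\ell|\nabla^2\ell|\leq C$. Write $\tau:=\log(1/\ell)$.

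Let $k_j:=j^m$, and let $\mathbf e_j$ be the first or the second basis vector of $\mathbb{C}^2$ according to the parity of $j$. Fix a large integer $j_0$, independent of $N$. For $j_0\leq j<N$, on the layer $\{j^2\leq\tau\leq(j+1)^2\}$ put
\begin{align*}
t:=\frac{\tau-j^2}{2j+1},\qquad\lambda(t):=\frac1{1-t}-\frac1t,\qquad\gamma:=\frac{k_{j+1}}{k_j}.
\end{align*}
Define $w_1,w_2\geq0$, as functions of $(y,r)$, by
\begin{align}\label{profile}
w_1^2+w_2^2=r^2,\qquad\frac{w_2}\ell=e^{\lambda(t)}\Big(\frac{w_1}\ell\Big)^\gamma,
\end{align}
with $w=(r,0)$ at $t=0$ and $w=(0,r)$ at $t=1$. For $\varphi\in\R/2\pi\mathbb{Z}$ set
\begin{align*}
F(y,r,\varphi):=\big(y,\ w_1e^{ik_j\varphi}\mathbf e_j+w_2e^{ik_{j+1}\varphi}\mathbf e_{j+1}\big).
\end{align*}
Set $F:=(y,re^{ik_{j_0}\varphi}\mathbf e_{j_0})$ where $\tau\leq j_0^2$, and $F:=(y,re^{ik_N\varphi}\mathbf e_N)$ where $\tau\geq N^2$.

To treat the two halves of a layer together, put
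\begin{align*}
(\xi,u,\kappa,a):=\begin{cases}(w_1,w_2,\gamma,e^\lambda)&\text{if }t\leq1/2,\\(w_2,w_1,1/\gamma,e^{-\lambda/\gamma})&\text{if }t>1/2.\end{cases}
\end{align*}
Then \eqref{profile} becomes
\begin{align}\label{graph}
\xi^2+u^2=r^2,\qquad u=A\xi^\kappa,\qquad A:=a(t)\ell^{1-\kappa}.
\end{align}
In both cases $\kappa$ is the ratio of the frequency attached to $u$ to the frequency attached to $\xi$. We have $|\kappa-1|\leq C/j$, so we may assume $2/3\leq\kappa\leq3/2$. On its half of $[0,1]$ the function $a$ has uniformly bounded $C^2$ norm, and it vanishes to infinite order at $0$ or $1$. By the implicit function theorem, $F$ is therefore smooth on $\{r>0\}$, also where two layers meet. It is an immersion, because $(y,r)$ is a smooth function of $F$ and $\partial_\varphi F\neq0$.

\medskip\noindent\emph{Step 2. Estimates in the $j$th layer.}
We show that
\begin{align}\label{layer}
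\text{the Jacobian of $F$ is at most }Ck_jr,\qquad|H|\leq\frac C{j\ell}.
\end{align}
Dilate so that $\ell=1$ at the point under consideration. There $r\leq C$, $0\leq A\leq1$ and $|\nabla A|+|\nabla^2A|\leq C/j$. Differentiating \eqref{graph} gives
\begin{align*}
d\xi=\frac{\xi(r\,dr-u\xi^\kappa\,dA)}{\xi^2+\kappa u^2},\qquad
du=\frac{\kappa ur\,dr+\xi^{2+\kappa}\,dA}{\xi^2+\kappa u^2}.
\end{align*}
Thus $|\nabla w|\leq C$. Since $|\partial_\varphi F|\leq Ck_jr$, the bound on the Jacobian follows.

If $j_0$ is large, the profile $\{\varphi=0\}$ is locally a graph $u=u(y,\xi)$. Put
\begin{align*}
J:=(1+|\nabla u|^2)^{1/2},\qquad L:=(\xi^2+\kappa^2u^2)^{1/2}.
\end{align*}
The $\varphi$-orbits are orthogonal to the profile, so the area is a constant multiple of $\int LJ\,dy\,d\xi$. The immersion is equivariant under a circle of isometries and under complex conjugation. Hence $|H|$ is independent of $\varphi$, and at $\varphi=0$ the vector $H$ is a real vector normal to the profile. The first variation of $\int LJ$ now gives
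\begin{align}\label{meancurvature}
|H|=\Big|\Div\frac{\nabla u}J-\frac{\kappa^2u-\xi u_\xi}{JL^2}\Big|.
\end{align}

Suppose first that $r<d(y)$. Then $A$ depends only on $y$, so that
\begin{align*}
\xi u_\xi=\kappa u,\qquad L^2=\xi^2(1+u_\xi^2),\qquad\kappa^2u-\xi u_\xi=\xi^2u_{\xi\xi}.
\end{align*}
Therefore
\begin{align*}
J|H|=\Big|\Delta u-\frac{\nabla^2u(\nabla u,\nabla u)}{J^2}-\frac{u_{\xi\xi}}{1+u_\xi^2}\Big|.
\end{align*}
The coefficient of $u_{\xi\xi}$ in this expression is $u_\xi^2|\nabla_yu|^2/(J^2(1+u_\xi^2))$. As $\kappa\geq2/3$ and $\xi\leq C$, we conclude that
\begin{align*}
|H|&\leq C\big(|\nabla_y^2u|+|\nabla_yu||\nabla_yu_\xi|+|\nabla_yu|^2|u_{\xi\xi}|\big)\\
&\leq\frac Cj\big(\xi^\kappa+\xi^{2\kappa-1}+\xi^{3\kappa-2}\big)\leq\frac Cj.
\end{align*}
The same computation shows that \eqref{meancurvature} vanishes when $A$ is constant.

Suppose next that $r\geq d(y)$. Then $r\geq c$, and so $c\leq\xi\leq C$ by \eqref{graph}. By implicit differentiation, the first and second derivatives of $u$ differ by at most $C/j$ from those of $A_0\xi^\kappa$, where $A_0$ is the value of $A$ at the point. Hence $|H|\leq C/j$ again, and \eqref{layer} is proved.

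\medskip\noindent\emph{Step 3. Conclusion.}
By \eqref{cantor}, the $\delta$-neighbourhood of $K$ in $\R^{m-2}$ has volume at most $C\delta^{m-2-\beta}$. Thus
\begin{align*}
\int_{\{\ell\leq\delta\}}r\;dy\,dr\leq C\delta^{m-\beta}=C\delta^p\qquad\text{for }\delta\leq1.
\end{align*}
By \eqref{layer}, each of the $2j+1$ unit intervals of $\tau$ in the $j$th layer contributes at most $Cj^{m-p}$ to $\int|H|^p$. The total is at most $C\sum_{j<N}j^{m+1-p}\leq CN^{m+2-p}$. In the same way, the area over $\{\tau\geq j_0^2\}$ is at most $C\sum_{j\leq N}j^me^{-pj^2}\leq C$.

The immersion $F$ defines an integral varifold. Its mass within distance $\varepsilon$ of $\R^{m-2}\times\{0\}$ is locally $O(\varepsilon^2)$, so a cut-off argument shows that \eqref{firstvariation} holds across this subspace. Its mean curvature is the average of that of $F$ over preimages, which does not increase the $L^p$ norm.

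Outside $B(0,2)$ the varifold is a plane with multiplicity $k_{j_0}$. Fix a closed smooth $m$-manifold containing the disc of radius $3$ in this plane. Replace the part of the varifold outside $B(0,2)$ by $k_{j_0}$ copies of that manifold with the disc of radius $2$ removed. The new part contributes at most $C$ to the mass and to $\int|H|^p$, and the result is $V_N$. For $x\in K$, the region $\{\tau\geq N^2\}$ supplies a flat disc centred at $x$ of radius $\delta_N$ and multiplicity $k_N=N^m$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{sharp}]
In both parts we use that $\int|H|^p\,d\mu$ is countably subadditive under sums of varifolds, by Jensen's inequality.

(i) For each $j\geq1$ cover $E$ by balls $B(x_{ij},r_{ij})$ with $\sum_ir_{ij}^{m-p}\leq4^{-j}$. Let $V$ be the sum over $i,j$ of round $m$-spheres with centre $x_{ij}$, radius $r_{ij}$ and multiplicity $2^j$. Its mass and $\int|H|^p\,d\mu$ are both at most $C\sum_j2^{-j}$. If $x\in B(x_{ij},r_{ij})$, then $\theta(x,2r_{ij})\geq c2^j$. So the upper density is infinite on $E$.

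(ii) Regard $V_N$ as a varifold in $\R^n$, and let $K_N$ be the closed $\delta_N$-neighbourhood of $K$ in $\R^n$. Then $\M V_N\geq2^{-m}N^m$ on $K_N$. If the inequality of Theorem \ref{main}(ii) held with a monotone set function $\mathcal{C}$ on the left, Lemma \ref{example} would give
\begin{align}\label{impossible}
\mathcal{C}(K_N)\leq CN^{2-p}.
\end{align}
This is false for $\mathcal{C}=\HH^\beta_\infty$, because $\HH^\beta_\infty(K)>0$.

Next, let $\sigma$ be the convolution of $\sigma_0$ with the normalized Lebesgue measure on $B(0,\delta_N)\subset\R^n$. It is a probability measure on $K_N$, and
\begin{align*}
\sigma(B(x,r))\leq C\min\{r^n\delta_N^{\beta-n},r^\beta,1\}.
\end{align*}
Hence $W^\beta_s\sigma\leq C\log(1/\delta_N)\leq CN^2$, and \eqref{wolff} gives $\capa^\beta_s(K_N)\geq cN^{2-2s}$. For $s<p/2$ this contradicts \eqref{impossible}.

Finally, let $V:=\sum_ii\,2^{-im}V_{2^i}$, the sum being over large $i$. This varifold is rectifiable and has finite mass, and
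\begin{align*}
\int|H|^p\;d\mu\leq C\sum_ii\,2^{i(2-p)}<\infty.
\end{align*}
Its mean curvature is perpendicular, since this holds for each summand and their tangent planes agree almost everywhere on overlaps. At every point of $K$ its lower density is at least $i$ for all large $i$, so its density is infinite there.
\end{proof}

\end{document}
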